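\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\FillRad}{\operatorname{FillRad}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{A filling radius inequality at every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the filling radius of a closed Riemannian $n$-manifold by the amount by which it falls short of Euclidean space at one single scale. The shortfall is a function $\Sc_t$ built from the mass and the second moment of Gaussians of variance $t$. It tends to the scalar curvature as $t\to0$. We prove that $\Sc_t\geq\kappa>0$ implies $\FillRad\leq 2\sqrt e\,n/\sqrt\kappa$, whatever the value of $t$. The threshold zero is sharp, and the bound is optimal up to an absolute factor. For nonnegative Ricci curvature, this proves Guth's comparison of ball volumes with the round sphere up to an absolute factor in the radius of the sphere.
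\end{abstract}

\maketitle

\section{Introduction}

The central step in Gromov's proof of the systolic inequality \cite{Gromov83} is the filling radius inequality
\begin{equation}\label{fill}
\FillRad(M,g)^n\leq A_n\cdot\Vol(M,g)
\end{equation}
for connected closed Riemannian $n$-manifolds. Brunnbauer \cite{Brunnbauer} showed that for $n\geq3$ the best constant on a given manifold is determined by $n$ and by orientability. He suggested that the round sphere attains it.

Guth (\cite{Guth11}, Conjecture 1) made a stronger, local conjecture. Scale the round $n$-sphere so that it has the same filling radius as $M$. Then for every $R>0$ some ball of radius $R$ in $M$ should have at least the volume of a ball of radius $R$ in the sphere. For large $R$ this is the sharp form of \eqref{fill}. For $R\to0$ it bounds the filling radius by the scalar curvature. For infinite filling radius it becomes Gromov's conjecture on large manifolds \cite{Gromov86}, which predicts balls of at least Euclidean volume. According to these conjectures, \emph{any} uniform loss against Euclidean space, at \emph{any} one scale, should bound the filling radius.

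The known results concern the two ends of this picture. Guth \cite{Guth11} bounded the filling radius when all balls of one radius are smaller than Euclidean ones by a large dimensional factor. Papasoglu \cite{Papasoglu} found a short proof, and Nabutovsky \cite{Nabutovsky} refined it to obtain $\FillRad\leq n\Vol^{1/n}$. At the infinitesimal end, it was recently proved in \cite{OpenAI} that $\Scal\geq\kappa>0$ bounds the codimension two Urysohn width. Hence $\FillRad\leq C_n/\sqrt\kappa$, with an unspecified constant $C_n$. At a fixed positive radius, Chodosh and Vikman \cite{CV} reached the Euclidean threshold for universal covers of closed surfaces, by uniformization.

We reach the Euclidean threshold in all dimensions and at every scale, with Gaussians in place of balls. For $t>0$ and $p\in M$ put
\[
Z_t(p):=(2\pi t)^{-n/2}\int_M e^{-d(p,y)^2/2t}\,d\vol(y).
\]
Let $\gamma_{p,t}$ be the probability measure proportional to $e^{-d(p,\cdot)^2/2t}\vol$, and put
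\[
\delta_t(p):=\frac1t\int_M d(p,y)^2\,d\gamma_{p,t}(y)=n+2t\,\partial_t\log Z_t(p).
\]
Thus $Z_t$ is a volume ratio and $\delta_t$ is a growth exponent. In $\mathbb R^n$ they equal $1$ and $n$. Define the \emph{scalar curvature at scale $t$} by
\[
\Sc_t(p):=\frac2t\Big(n-\delta_t(p)-\int_M\log Z_t\,d\gamma_{p,t}\Big).
\]
It depends only on the distance and the volume measure. Normal coordinates give $Z_t=1-\frac t6\Scal+O(t^2)$ and $\delta_t=n-\frac t3\Scal+O(t^2)$. So $\Sc_t\to\Scal$ uniformly as $t\to0$.

\begin{thm}\label{intro_thm}
Let $(M,g)$ be a connected closed Riemannian $n$-manifold. If $\Sc_t\geq\kappa>0$ on $M$ for one value of $t>0$, then for every coefficient ring
\[
\FillRad(M,g)\leq2\sqrt{\frac{e\,n\,t}{e^{\kappa t/n}-1}}\leq 2\sqrt e\,\frac n{\sqrt\kappa}.
\]
\end{thm}

Nothing is assumed about the topology or about the other scales. Flat tori satisfy $\Sc_t\geq0$ and can have arbitrarily large filling radius, so the threshold is sharp. The unit sphere has filling radius $\frac12\arccos(-\frac1{n+1})>\frac\pi4$ by \cite{Katz}, and $\Sc_t\to n(n-1)$ on it. So for $n\geq2$ the constant $2\sqrt e\,n$ is optimal up to an absolute factor.

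Write $V(p,r)$ for the volume of the ball of radius $r$ about $p$. When $V(p,r)/r^n$ is nonincreasing, Gaussians can be replaced by balls of one radius.

\begin{cor}\label{balls}
Let $(M,g)$ be connected and closed, of dimension $n\geq2$. Suppose that $V(p,r)/r^n$ is nonincreasing in $r$ for every $p$, as is the case for nonnegative Ricci curvature. If for one $R>0$ no ball of radius $R$ in $M$ has larger volume than a ball of radius $R$ in the round $n$-sphere of radius $\rho$, then
\[
\FillRad(M,g)\leq 88\rho.
\]
\end{cor}

For this class of manifolds, this is Guth's conjecture up to a factor that depends neither on $n$ nor on $R$. We do not prove the exact conjectures of Brunnbauer and Guth. What is missing is explained in the last section.

Theorem \ref{intro_thm} is a case of the more detailed Theorem \ref{main}, which allows an arbitrary Markov kernel in place of the Gaussians. The constant kernel gives $\FillRad\leq\sqrt{2n/\pi e}\cdot\Vol^{1/n}$, which has the same order in $n$ as the round sphere.

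The idea of the proof is to move $M$ into the space of its probability measures. We single out the measures that satisfy a Poincar\'e inequality with constant $s$ and have at least the conditional entropy of a Euclidean Gaussian of variance $s$. Very small Gaussians qualify, so $M$ maps into this set. The hypothesis bounds $s$ from above, and this keeps the set close to $M$ in $L^\infty(M)$. Entropy is concave in every direction, whereas the variance of a function is concave in only one. The balance between the two rules out critical points of index $n$ or more. By Morse theory, the fundamental class vanishes.

Several ingredients are borrowed. Filling by probability measures and the use of the Fisher metric come from Besson, Courtois, and Gallot \cite{BCG}. The hypothesis of Theorem \ref{main} is the failure of Stam's inequality \cite{Stam}, and $\Sc_t$ is modelled on Perelman's entropy \cite{Perelman}. The second derivative estimates are Cram\'er--Rao inequalities, and they resemble the covariance estimates in Eldan's stochastic localization \cite{Eldan}. Bounding a Morse index by a partial trace of the Hessian follows Sha \cite{Sha} and Wu \cite{Wu}. For recent heat kernel methods under nonnegative Ricci and positive scalar curvature see \cite{Ge} and \cite{KZ}.

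Section \ref{defs} contains the definitions. In section \ref{axioms} we prove a Morse theoretic statement from two axioms and check these axioms for measures. The results are deduced in section \ref{proofs}, and open questions are collected in section \ref{remarks}.

\section{Filling radius and kernels}\label{defs}

Throughout, $(M,g)$ is a connected closed Riemannian $n$-manifold with distance $d$ and volume measure $\vol$. Let $\iota:M\to L^\infty(M)$, $p\mapsto d(p,\cdot)$, be the Kuratowski embedding, and let $U_r$ be the open $r$-neighborhood of its image. The \emph{filling radius} with coefficients in $\mathbb K$ is the infimum of all $r$ for which $\iota_*:H_n(M;\mathbb K)\to H_n(U_r;\mathbb K)$ is zero.

A \emph{density} is a bounded measurable function $\mu\geq0$ on $M$ with $\int\mu\,d\vol=1$. We identify it with the measure $\mu\vol$ and put
\[
b(\mu):=\int d(p,\cdot)\,d\mu(p)\in L^\infty(M),\qquad D(\mu):=\iint d(p,p')\,d\mu(p)\,d\mu(p').
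\]
By the triangle inequality,
\begin{equation}\label{bary}
\|b(\mu)-\iota(x)\|\leq\int d(x,\cdot)\,d\mu\qquad\text{for all }x\in M.
\end{equation}
Averaging over $x$ with respect to $\mu$ shows that $b(\mu)\in U_r$ whenever $D(\mu)<r$.

\begin{defn}
A \emph{kernel} on $M$ consists of a probability space $(Y,m)$ and two measurable functions $k,q:M\times Y\to(0,\infty)$. Both are bounded, bounded away from zero, and uniformly Lipschitz in the first variable, and
\[
\int_Yk(p,y)\,dm(y)=1,\qquad\int_Mq(p,y)\,d\vol(p)=1
\]
for all $p$ and $y$. The \emph{cross entropy} of the kernel is the continuous function
\[
H(p):=-\int_Yk(p,y)\log q(p,y)\,dm(y).
\]
For $\varphi\in L^2(m)$ put
\[
K\varphi(p):=\int_Y\varphi(y)k(p,y)\,dm(y),\qquad v_\varphi:=K(\varphi^2)-(K\varphi)^2.
\]
A smooth Riemannian metric $h$ \emph{dominates} the kernel if $|dK\varphi|_h^2\leq v_\varphi$ almost everywhere, for every $\varphi\in L^2(m)$.
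\end{defn}

Fix a kernel. For a density $\mu$ let $\mu_Y(y):=\int k(p,y)\,d\mu(p)$, and define
\[
E(\mu):=\iint\mu k\log\frac{\mu k}{\mu_Yq}\,d\vol\,dm.
\]
For each $y$, both $\mu k(\cdot,y)/\mu_Y(y)$ and $q(\cdot,y)$ are densities. So $E$ is an average of relative entropies, and
\begin{equation}\label{nonneg}
E(\mu)\geq0.
\end{equation}
Expanding the logarithm gives
\begin{equation}\label{expand}
E(\mu)=\int\mu\log\mu\,d\vol+\int H\,d\mu+\iint\mu k\log\frac k{\mu_Y}\,d\vol\,dm.
\end{equation}
In particular, $E$ is uniformly $L^1$-continuous on every uniformly bounded set of densities.

The next lemma turns a Poincar\'e inequality into a convexity estimate for $E$.

\begin{lem}\label{convex}
Let $s>0$, and suppose that $\Var_\mu(K\varphi)\leq s\int v_\varphi\,d\mu$ for all $\varphi\in L^2(m)$. Then every bounded function $a$ with $\int a\,d\mu=0$ satisfies
\[
\frac{d^2}{d\lambda^2}\Big|_{\lambda=0}E\big((1+\lambda a)\mu\big)\geq\frac1{1+s}\int a^2\,d\mu.
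\]
\end{lem}

\begin{proof}
Put $\varphi(y):=\mu_Y(y)^{-1}\int a(p)k(p,y)\,d\mu(p)$ and $A^2:=\int\varphi^2\mu_Y\,dm$. Up to terms linear in $\mu$, the function $E$ is $\int\mu\log\mu\,d\vol-\int\mu_Y\log\mu_Y\,dm$. Its second derivative is therefore $\int a^2\,d\mu-A^2$.

Since $\int\varphi\mu_Y\,dm=0$, we have
\[
A^2=\Var_\mu(K\varphi)+\int v_\varphi\,d\mu\geq\Big(1+\frac1s\Big)\Var_\mu(K\varphi).
\]
On the other hand, by Fubini and Cauchy--Schwarz,
\[
A^2=\int a\,K\varphi\,d\mu\leq\Big(\int a^2\,d\mu\Big)^{1/2}\Var_\mu(K\varphi)^{1/2}.
\]
Together these give $A^2\leq\frac s{1+s}\int a^2\,d\mu$, which proves the lemma.
\end{proof}

\section{Axioms for families of constraints}\label{axioms}

Let $W$ be an open simplex, and let $\mathcal G$ be a family of smooth functions $G(w,s)$ on $W\times(0,\infty)$. Put
\[
\Omega:=\{(w,s)\mid G(w,s)\leq0\text{ for all }G\in\mathcal G\}.
\]

\begin{defn}
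The family satisfies the \emph{compactness axiom} if it has a member $G_0$ with the following property. For every $\sigma>0$ the set $A_\sigma:=\{G_0\leq0,\ s\geq\sigma\}$ is compact, and $\mathcal G$ is totally bounded in the uniform norm on $A_\sigma$.

It satisfies the \emph{heat axiom} in dimension $n$ if, at every point of $\Omega$, every $n$-dimensional subspace of the tangent space of $W$ has a basis $u_1,\dots,u_n$ such that
\begin{equation}\label{heat}
\partial_sG\leq\sum_{i=1}^n\partial_{u_i}^2G\qquad\text{for all }G\in\mathcal G
\end{equation}
at that point.
\end{defn}

All second derivatives refer to the affine structure.

\begin{prop}\label{morse}
Suppose that both axioms hold. Let $C\subset W\times(0,\infty)$ be a compact set with $\sup_{G\in\mathcal G}\max_CG<0$. Then there is a set $X$ with $C\subset X\subset\Omega$ that has the homotopy type of a finite CW complex of dimension less than $n$.
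\end{prop}

\begin{proof}
Choose $\beta,\sigma>0$ such that $G\leq-2\beta$ for all $G\in\mathcal G$ and $s\geq2\sigma$ on $C$. Choose a finite subfamily $\mathcal G_0$ that contains $G_0$ and is $\beta$-dense in $\mathcal G$ on $A_\sigma$. Put
\[
F:=\sum_{G\in\mathcal G_0}e^{\Lambda(G+\beta)},
\]
with $\Lambda>0$ so large that $F<\frac12$ on $C$. If $F\leq1$ and $s\geq\sigma$ at a point, then all members of $\mathcal G_0$ are at most $-\beta$ there. The point thus lies in $A_\sigma\cap\Omega$. Since the exponential function is increasing and convex, $F$ satisfies \eqref{heat} at such points, with the same bases.

Fix a regular value $c\in(\frac12,1)$ of $F$. For $\alpha>0$ consider the function
\[
\Psi_\alpha:=-s-\alpha\log(c-F)
\]
on the open set $\{F<c\}$. We have $\Psi_\alpha>-s$. Hence $S_\alpha:=\{\Psi_\alpha\leq-\sigma\}$ lies in $A_\sigma\cap\Omega$. It is compact, because $s$ is bounded on $A_\sigma$ and $-\log(c-F)\to\infty$ as $F\to c$. For small $\alpha$ we have $\Psi_\alpha<-\frac32\sigma$ on $C$.

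We claim that, for small $\alpha$, there is no critical point of $\Psi_\alpha$ in $S_\alpha$ at which the Hessian is nonpositive on an $n$-dimensional subspace. At a critical point,
\[
\partial_wF=0,\qquad\alpha\,\partial_sF=c-F>0,
\]
and the Hessian of $\Psi_\alpha$ is a positive multiple of
\begin{equation}\label{hess}
\Hess F+\frac{\partial_sF}\alpha\,ds\otimes ds.
\end{equation}
Suppose that the claim fails for a sequence $\alpha_j\to0$, at points $z_j$ and on subspaces $P_j$. After passing to a subsequence, $z_j\to z\in A_\sigma$ and $P_j\to P$. At $z$ we have $F=c$, $\partial_wF=0$, and $\partial_sF\geq0$. As $c$ is a regular value, $\partial_sF(z)>0$.

The coefficient of $ds\otimes ds$ in \eqref{hess} therefore tends to $+\infty$. It follows that $P\subset\ker ds$ and that $\Hess F\leq0$ on $P$. For the basis of $P$ given by the heat axiom we obtain
\[
0<\partial_sF(z)\leq\sum_i\partial_{u_i}^2F(z)\leq0.
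\]
This contradiction proves the claim.

Fix such an $\alpha$. Approximate $\Psi_\alpha$ by a Morse function $\Psi$, within $\sigma/8$ everywhere and in the $C^2$ topology on $S_\alpha$. By the claim and compactness, a close enough approximation has only critical points of index less than $n$ in $S_\alpha$. Take a regular value $\ell\in(-\frac54\sigma,-\frac98\sigma)$ of $\Psi$ and put $X:=\{\Psi\leq\ell\}$. Then $X$ is compact and $C\subset X\subset S_\alpha$. By Morse theory (\cite{Milnor}, \S3), $X$ is homotopy equivalent to a complex with one cell for each critical point, of dimension equal to its index.
\end{proof}

We now describe the family to which this will be applied. Fix a kernel, densities $\nu_1,\dots,\nu_N$, and positive numbers $\tau,\varepsilon,\eta,\zeta$ with $\eta<\varepsilon$. Let $W:=\{w_i>0,\ \sum w_i=1\}$ and put
\[
\mu_w:=\sum_iw_i\nu_i,\qquad B(w):=-\sum_i\log w_i\geq0.
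\]
Let $\mathcal G$ consist of the functions
\begin{align*}
G_0&:=E(\mu_w)+\zeta B(w)-\frac n2\log\Big(1+\frac1s\Big)+\varepsilon-\eta,\\
G_\varphi&:=\Var_{\mu_w}(K\varphi)-s\int v_\varphi\,d\mu_w,\\
G_f&:=\Var_{\mu_w}(f)-s\tau,\\
G_D&:=D(\mu_w)-2\sqrt{n\tau s}-\eta.
\end{align*}
Here $\varphi$ runs over the functions on $Y$ with $\int\varphi\,dm=0$ and $\int\varphi^2\,dm=1$. The function $f$ runs over the $1$-Lipschitz functions on $(M,g)$ that vanish at a fixed point. The functions $K\varphi$, $v_\varphi$, and $f$ are uniformly bounded.

A tangent vector $u$ of $W$ at $w$ changes $\mu_w$ by $a\mu_w$, where $a:=\sum u_i\nu_i/\mu_w$ on $\{\mu_w>0\}$. This function is bounded, locally uniformly in $w$, and has mean zero. We call it the \emph{score} of $u$. Differentiation under the integral shows that $E(\mu_w)$ is smooth on $W$.

\begin{lem}[Compactness axiom]\label{compact}
The family $\mathcal G$ satisfies the compactness axiom. On $\Omega$ one has
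\[
D(\mu_w)\leq2\sqrt{\frac{n\tau}{e^{2(\varepsilon-\eta)/n}-1}}+\eta.
\]
\end{lem}

\begin{proof}
By \eqref{nonneg}, the inequality $G_0\leq0$ implies $\frac n2\log(1+\frac1s)\geq\varepsilon-\eta$, that is,
\[
s\leq\big(e^{2(\varepsilon-\eta)/n}-1\big)^{-1}.
\]
Together with $G_D\leq0$ this gives the bound on $D$. If moreover $s\geq\sigma$, then $B(w)$ is bounded, so $A_\sigma$ is compact. The functions $G_\varphi$ and $G_f$ are polynomials of degree at most two in $(w,s)$ with uniformly bounded coefficients. Hence the family is totally bounded on $A_\sigma$.
\end{proof}

\begin{lem}[Heat axiom]\label{heatlem}
The family $\mathcal G$ satisfies the heat axiom in dimension $n$.
\end{lem}

\begin{proof}
Let $(w,s)\in\Omega$ and write $\mu=\mu_w$. The inequalities $G_\varphi\leq0$ give the hypothesis of Lemma \ref{convex}. Since $B$ is strictly convex, the Hessian $Q$ of $E(\mu_w)+\zeta B(w)$ is positive definite, and
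\[
\int a^2\,d\mu\leq(1+s)\,Q(u,u)
\]
for every tangent vector $u$ with score $a$.

In the given subspace, choose a $Q$-orthogonal basis with
\[
Q(u_i,u_i)=\frac1{2s(1+s)}.
\]
Let $a_1,\dots,a_n$ be the scores, and write $L:=\sum_i\partial_{u_i}^2$. The linear map $\mathbb R^n\to L^2(\mu)$, $x\mapsto\sum x_ia_i$, has squared norm at most $1/2s$, and so has its adjoint. As the scores have mean zero, this gives
\begin{equation}\label{CR}
\sum_i\Big(\int\psi a_i\,d\mu\Big)^2\leq\frac{\Var_\mu(\psi)}{2s}\quad\text{for all }\psi\in L^2(\mu),\qquad\sum_i\int a_i^2\,d\mu\leq\frac n{2s}.
\end{equation}

For $G_0$ we have equality in \eqref{heat}:
\[
\partial_sG_0=\frac n{2s(1+s)}=LG_0.
\]
The only nonlinear term in a variance is minus the square of the mean. So \eqref{CR} and $G_\varphi\leq0$ give
\[
LG_\varphi=-2\sum_i\Big(\int K\varphi\,a_i\,d\mu\Big)^2\geq-\frac{\Var_\mu(K\varphi)}s\geq-\int v_\varphi\,d\mu=\partial_sG_\varphi.
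\]
In the same way, $LG_f\geq-\Var_\mu(f)/s\geq-\tau=\partial_sG_f$.

Finally, put $F_i(p'):=\int d(p,p')a_i(p)\,d\mu(p)$. The function $d(\cdot,p')$ is $1$-Lipschitz, so its variance is at most $s\tau$. By \eqref{CR}, $\sum_iF_i(p')^2\leq\tau/2$ for every $p'$. The Cauchy--Schwarz inequality now yields
\[
LG_D=2\sum_i\int F_ia_i\,d\mu\geq-2\sqrt{\frac\tau2}\sqrt{\frac n{2s}}=-\sqrt{\frac{n\tau}s}=\partial_sG_D.\qedhere
\]
\end{proof}

\section{The filling inequalities}\label{proofs}

We can now prove the general form of the main result.

\begin{thm}\label{main}
Let $(M,g)$ be a connected closed Riemannian $n$-manifold, equipped with a kernel of cross entropy $H$. Let $h$ be a Riemannian metric that dominates the kernel and satisfies $h\geq g/\tau$ for some $\tau>0$. Suppose that
\begin{equation}\label{stam}
H+\log\frac{d\vol_h}{d\vol}\leq\frac n2\log(2\pi e)-\varepsilon
\end{equation}
on $M$, where $\varepsilon>0$. Put
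\[
r_0:=2\sqrt{\frac{n\tau}{e^{2\varepsilon/n}-1}}.
\]
Then for every $r>r_0$ the map $\iota:M\to U_r$ factors up to homotopy through a finite complex of dimension less than $n$. In particular, $\FillRad(M,g)\leq r_0$ for every coefficient ring.
\end{thm}

\begin{proof}
Choose $\eta\in(0,\varepsilon)$ so small that the bound in Lemma \ref{compact} is less than $r$. In particular $\eta<r$.

\emph{Step 1: small Gaussians.} For $x\in M$ and small $\sigma>0$, take the centered Gaussian measure of covariance $\sigma$ times the identity on $(T_xM,h)$. Condition it on the ball of radius $\sigma^{1/4}$, and push it forward by the exponential map of $h$. Call the resulting density $\nu_x$. For fixed $\sigma$ these densities are uniformly bounded and depend continuously on $x$ in $L^1$. All error terms below refer to $\sigma\to0$ and are uniform in $x$.

The conditioning discards an exponentially small mass, and the exponential map is $(1+o(1))$-bi-Lipschitz on the ball. Hence
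\[
\int\nu_x\log\nu_x\,d\vol=-\frac n2\log(2\pi e\sigma)+\log\frac{d\vol_h}{d\vol}(x)+o(1).
\]
The second term in \eqref{expand} is $H(x)+o(1)$. The third is $o(1)$, since $k(p,y)/(\nu_x)_Y(y)\to1$ uniformly for $p$ in the support of $\nu_x$. So \eqref{stam} gives
\begin{equation}\label{initE}
E(\nu_x)\leq-\frac n2\log\sigma-\varepsilon+o(1).
\end{equation}

A Gaussian of covariance $\sigma$ times the identity, conditioned on a convex set, satisfies the Poincar\'e inequality with constant $\sigma$, by \cite{BL}. Thus every Lipschitz function $\psi$ on $M$ satisfies
\begin{equation}\label{initP}
\Var_{\nu_x}(\psi)\leq(1+o(1))\,\sigma\int|d\psi|_h^2\,d\nu_x,
\end{equation}
with $o(1)$ independent of $\psi$. We have $|dK\varphi|_h^2\leq v_\varphi$ by domination, and $|df|_h^2\leq\tau$ for $1$-Lipschitz $f$. Moreover, $v_\varphi\geq\inf k>0$ for the normalized functions $\varphi$ of section \ref{axioms}.

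Put $s_0:=e^{\eta/n}\sigma$. The formulas defining $\mathcal G$ make sense for any density in place of $\mu_w$ if the term $\zeta B$ is omitted. Evaluate them at $(\nu_x,s_0)$. By \eqref{initE}, the value of $G_0$ is at most $-\eta/2+o(1)$. By \eqref{initP}, the values of $G_\varphi$ and $G_f$ are at most a negative constant times $\sigma$. The value of $G_D$ is $-\eta+o(1)$. We fix $\sigma$ so small that all these values have a common negative upper bound and that $\int d(x,\cdot)\,d\nu_x<\eta/2$ for all $x$.

\emph{Step 2: a finite simplex.} Take a partition of unity $\chi_1,\dots,\chi_N$ subordinate to small balls with centers $x_i$. For a small $\theta>0$ put
\[
\nu_i:=\nu_{x_i},\qquad w_i(x):=(1-\theta)\chi_i(x)+\theta/N.
\]
This defines a continuous map $w:M\to W$. If the balls and $\theta$ are small, then $\mu_{w(x)}$ is uniformly as close to $\nu_x$ in $L^1$ as we wish, and it obeys the same upper bound as the $\nu_x$. The expressions considered in Step 1 are uniformly equicontinuous in $L^1$ on such densities. So they still have a common negative upper bound at the points $(\mu_{w(x)},s_0)$, and
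\begin{equation}\label{close}
\int d(x,\cdot)\,d\mu_{w(x)}<\eta.
\end{equation}
The function $B$ is bounded on the compact set $w(M)$. For small $\zeta>0$, the set $C:=w(M)\times\{s_0\}$ therefore satisfies the hypothesis of Proposition \ref{morse}.

\emph{Step 3: conclusion.} By Lemmas \ref{compact} and \ref{heatlem} and Proposition \ref{morse}, there is a set $X$ with $C\subset X\subset\Omega$ that is homotopy equivalent to a finite complex of dimension less than $n$. On $X$ we have $D(\mu_w)<r$, so $(w,s)\mapsto b(\mu_w)$ maps $X$ continuously into $U_r$. The composition
\[
M\longrightarrow X\longrightarrow U_r,\qquad x\longmapsto b(\mu_{w(x)}),
\]
is within distance $\eta<r$ of $\iota$, by \eqref{bary} and \eqref{close}. The linear homotopy between the two maps stays in $U_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_thm}]
Let $Y=M$ with the normalized volume measure $m$. Define a kernel by
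\[
k(p,\cdot)\,m=\gamma_{p,t},\qquad q(p,y)=\frac{e^{-d(p,y)^2/2t}}{(2\pi t)^{n/2}Z_t(y)}.
\]
Its cross entropy is
\begin{equation}\label{H}
H(p)=\frac{\delta_t(p)}2+\frac n2\log(2\pi t)+\int\log Z_t\,d\gamma_{p,t}.
\end{equation}

For $y$ outside the cut locus of $p$, let $\xi(p,y)\in T_p^*M$ be the differential of $-d(\cdot,y)^2/2t$ at $p$. Its norm is $d(p,y)/t$. The cut locus is a null set. By dominated convergence, the tensor
\[
j(p):=\int\xi(p,y)\otimes\xi(p,y)\,d\gamma_{p,t}(y)
\]
is continuous in $p$, and
\[
dK\varphi(p)=\int\big(\varphi(y)-K\varphi(p)\big)\,\xi(p,y)\,d\gamma_{p,t}(y).
\]
Cauchy--Schwarz gives $(dK\varphi(u))^2\leq v_\varphi\,j(u,u)$ for all tangent vectors $u$. So every smooth metric $h\geq j$ dominates the kernel.

Let $\lambda_1,\dots,\lambda_n\geq0$ be the eigenvalues of $tj$ with respect to $g$. Their sum is $\delta_t$. Let $h_0$ be the continuous metric with the same eigenspaces and with eigenvalues $t^{-1}\max(\lambda_i,e^{-1})$. Then $h_0\geq j$ and $h_0\geq g/(et)$. Since $\log\max(\lambda,e^{-1})\leq\lambda-1$ for all $\lambda\geq0$,
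\[
\log\frac{d\vol_{h_0}}{d\vol}\leq-\frac n2\log t+\frac{\delta_t-n}2.
\]
Adding \eqref{H}, we find
\[
H+\log\frac{d\vol_{h_0}}{d\vol}\leq\frac n2\log(2\pi e)-\frac t2\Sc_t.
\]
Smooth metrics $h\geq h_0$ approximate $h_0$ uniformly. Thus Theorem \ref{main} applies with $\tau=et$ and any positive $\varepsilon<\kappa t/2$. This proves the first inequality. The second follows from $e^x-1\geq x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{balls}]
Scale so that $\rho=1$. If $R>\pi$, the hypothesis also holds for $R=\pi$, so we may assume $R\leq\pi$. Put $v(p,r):=V(p,r)/(\omega_nr^n)$, where $\omega_n$ is the volume of the Euclidean unit ball. This ratio is nonincreasing in $r$ and at most one.

We first estimate $v(p,R)$. On $[0,\pi]$ we have $\sin r\leq re^{-r^2/6}$. Also $(n-1)/6\geq n/12$ and $R^2/12<1$. By Jensen's inequality,
\begin{align*}
v(p,R)&\leq\frac n{R^n}\int_0^R\sin^{n-1}r\,dr\leq\int_0^1nu^{n-1}\big(e^{-nu^2}\big)^{R^2/12}\,du\\
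&\leq\Big(\int_0^\infty nu^{n-1}e^{-nu^2}\,du\Big)^{R^2/12}=\Big(\frac{\Gamma(n/2+1)}{n^{n/2}}\Big)^{R^2/12}\leq2^{-nR^2/24}.
\end{align*}
The last step uses $\Gamma(x+1)\leq x^x$ for $x\geq1$. Hence $v(p,R)\leq e^{-a}$, where $a:=nR^2/35\leq n/2$.

Let $\chi$ be the length of a standard Gaussian vector in $\mathbb R^{n+2}$. Integration by parts gives
\[
Z_t(p)=\mathbb E\,v(p,\sqrt t\,\chi).
\]
So $Z_t(p)$ is nonincreasing in $t$, which means that $\delta_t\leq n$.

Take $t=e^3R^2/n$. The Chernoff bound $\mathbb P(\chi^2\leq xn)\leq(xe^{1-x})^{n/2}$, valid for $0<x<1$, shows that $\mathbb P(\sqrt t\,\chi\leq R)\leq e^{-n}$. Therefore
\[
Z_t\leq e^{-a}+(1-e^{-a})e^{-n}\leq e^{-a}+(1-e^{-a/2})e^{-a/2}=e^{-a/2},
\]
where we used $1-e^{-a}\leq2(1-e^{-a/2})$ and $2e^{-n}\leq e^{-a/2}$. It follows that $\Sc_t\geq a/t=n^2/(35e^3)$. Theorem \ref{intro_thm} gives $\FillRad(M,g)\leq2e^2\sqrt{35}<88$.
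\end{proof}

\section{Remarks and questions}\label{remarks}

Theorem \ref{main} contains both ends of the picture described in the introduction. Letting $t\to0$ in Theorem \ref{intro_thm} shows that
\[
\Scal\geq\kappa>0\quad\text{implies}\quad\FillRad(M,g)\leq2\sqrt e\,n/\sqrt\kappa.
\]
At the other end, let $Y$ be a point, $k=1$, $q=1/\Vol(M,g)$, and $h=g/\tau$. For large $\tau$, condition \eqref{stam} holds with $e^{2\varepsilon/n}=2\pi e\tau/\Vol(M,g)^{2/n}$. Letting $\tau\to\infty$ gives
\[
\FillRad(M,g)\leq\sqrt{\frac{2n}{\pi e}}\cdot\Vol(M,g)^{1/n}.
\]
On the round sphere, the ratio of the right side to the left side tends to $8/\pi$ as $n\to\infty$. Our argument does not remove this factor, so it does not decide whether the sphere is extremal.

The hypothesis of Theorem \ref{intro_thm} involves the growth exponent $\delta_t$ as well as the volume ratio $Z_t$. For homogeneous manifolds the ratio alone is enough.

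\begin{cor}
Suppose that for every $r$ all balls of radius $r$ in $M$ have the same volume. If $Z_T\leq e^{-a}$ for some $T,a>0$, then
\[
\FillRad(M,g)\leq2n\sqrt{\frac{eT}{6a}}.
\]
\end{cor}

\begin{proof}
Here $Z_t$ does not depend on the point, so $\sqrt t\,\Sc_t=-4\,\partial_t(\sqrt t\log Z_t)$. Hence $\int_0^T\sqrt t\,\Sc_t\,dt\geq4a\sqrt T$. It follows that $\Sc_t\geq6a/T$ for some $t\leq T$, and Theorem \ref{intro_thm} applies.
\end{proof}

On a general manifold, the same integration shows that each point with $Z_T<1$ has a scale at which $n-\delta_t-\log Z_t$ is positive. But this scale may vary from point to point, while Theorem \ref{main} needs one kernel that works on all of $M$. We do not know how to combine different scales without losing the sharp threshold. This is one obstacle to Gromov's conjecture for balls. A second is the passage from balls to Gaussians, for which Corollary \ref{balls} uses monotonicity.

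It would be interesting to know whether $\Sc_t\geq\kappa$ also bounds the Urysohn $(n-1)$-width. Proposition \ref{morse} yields a complex of the right dimension, but it does not control the diameters of the fibers. For balls of a fixed radius, the corresponding statement in codimension two is false, by Kumar and Sen \cite{KS}.

Finally, the proof gives no control on the volume of the filling. So it says nothing about the second constant studied in \cite{Brunnbauer}, the optimal ratio of $\operatorname{FillVol}^{n/(n+1)}$ to the volume. Is that ratio bounded independently of the dimension?

\begin{thebibliography}{99}

\bibitem{BCG} G. Besson, G. Courtois, and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.

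\bibitem{Brunnbauer} M. Brunnbauer, \emph{Filling inequalities do not depend on topology}, arXiv:0706.2790.

\bibitem{CV} O. Chodosh and N. Vikman, \emph{Macroscopic scalar curvature bounds on surfaces}, arXiv:2609.00186.

\bibitem{Eldan} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013), 532--569.

\bibitem{Ge} J. Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.

\bibitem{Gromov83} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983), 1--147.

\bibitem{Gromov86} M. Gromov, \emph{Large Riemannian manifolds}, Curvature and topology of Riemannian manifolds (Katata, 1985), Lecture Notes in Math. 1201, Springer, 1986, 108--121.

\bibitem{Guth11} L. Guth, \emph{Volumes of balls in large Riemannian manifolds}, Ann. of Math. \textbf{173} (2011), 51--76.

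\bibitem{Katz} M. Katz, \emph{The filling radius of two-point homogeneous spaces}, J. Differential Geom. \textbf{18} (1983), 505--511.

\bibitem{KZ} B. Kong and X. Zhu, \emph{Positive scalar curvature and volume growth}, arXiv:2608.14438.

\bibitem{KS} A. Kumar and B. Sen, \emph{Urysohn width and macroscopic scalar curvature}, arXiv:2601.14669.

\bibitem{Milnor} J. Milnor, \emph{Morse theory}, Ann. of Math. Studies 51, Princeton University Press, 1963.

\bibitem{Nabutovsky} A. Nabutovsky, \emph{Linear bounds for constants in Gromov's systolic inequality and related results}, Geom. Topol. \textbf{26} (2022), 3123--3142.

\bibitem{OpenAI} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, September 2026, github.com/openai/math.

\bibitem{Papasoglu} P. Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. \textbf{30} (2020), 574--587.

\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

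\bibitem{Sha} J.-P. Sha, \emph{$p$-convex Riemannian manifolds}, Invent. Math. \textbf{83} (1986), 437--447.

\bibitem{Stam} A. J. Stam, \emph{Some inequalities satisfied by the quantities of information of Fisher and Shannon}, Information and Control \textbf{2} (1959), 101--112.

\bibitem{Wu} H. Wu, \emph{Manifolds of partially positive curvature}, Indiana Univ. Math. J. \textbf{36} (1987), 525--548.

\end{thebibliography}

\end{document}
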